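\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\def\a{\alpha}
\def\b{\beta}
\def\l{\lambda}
\def\e{\varepsilon}
\def\w{\omega}
\def\vp{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\numberwithin{equation}{section}

\begin{document}

\title[Partially positive curvature operator]{Manifolds with partially positive curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C20, 53C21, 53C24}

\keywords{Curvature operator, Bochner technique, Betti numbers, Wink's conjecture, rigidity theorem}

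\begin{abstract}
We prove two lower bounds for the curvature term in the Bochner formula for differential forms. The first one says that this term is at least four times the sum of the negative eigenvalues of the curvature operator, in all dimensions and degrees. Hence the $p$-th Betti number of a closed $n$-manifold with $\frac{p(n-p)}{4}$-positive curvature operator vanishes. This has the optimal order of growth and proves a conjecture of Wink up to a factor of two. The second one gives the sharp constant conjectured by Wink whenever the absolute value of the curvature operator has Ricci contraction proportional to the metric.
\end{abstract}

\maketitle

\section{Introduction}

How much positivity of the curvature operator is needed to control the topology of a manifold is an old question. Meyer \cite{Meyer71} used the Bochner technique to show that a closed orientable manifold with positive curvature operator is a real homology sphere, and Gallot and Meyer \cite{GM75} treated the nonnegative case. Using the Ricci flow, B\"ohm and Wilking \cite{BW08} proved that two-positivity forces a closed manifold to be diffeomorphic to a spherical space form.

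Let $\l_1\leq\l_2\leq\cdots$ be the eigenvalues of the curvature operator $R$ on two-forms. For a real number $1\leq k<\binom n2$ we write
\[
\l_1+\cdots+\l_k:=\l_1+\cdots+\l_{\lfloor k\rfloor}+(k-\lfloor k\rfloor)\l_{\lfloor k\rfloor+1}.
\]
We call $R$ \emph{$k$-positive} (respectively, \emph{$k$-nonnegative}) if this number is positive (respectively, nonnegative) at every point. Petersen and Wink discovered that the Bochner technique allows $k$ to grow with the dimension.

\begin{theorem}[Petersen-Wink \cite{PW21}]\label{thm PW}
Let $1\leq p\leq\frac n2$. If a closed Riemannian manifold $(M^n,g)$ has $(n-p)$-positive curvature operator, then $b_p(M)=b_{n-p}(M)=0$.
\end{theorem}

The hypothesis of Theorem \ref{thm PW} is most restrictive in the middle degree. The basic example behaves in the opposite way: the curvature operator of $\mathbb S^p\times\mathbb S^{n-p}$ has a kernel of dimension $p(n-p)$. Recently, Wink \cite{Wink26} replaced $n-p$ by $n-p+\e(p,n)$ for $3\leq p\leq\frac n2$ and some $\e(p,n)>0$, and he proposed the following.

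\begin{conjecture}[Wink {\cite[Conjecture B]{Wink26}}]\label{conj}
Let $2\leq p\leq n-2$. If a closed Riemannian manifold $(M^n,g)$ has $\frac{p(n-p)}2$-positive curvature operator, then $b_p(M)=0$.
\end{conjecture}

The case $p=2$ is contained in Theorem \ref{thm PW}, and Wink proved the case $n=6$ by means of a normal form for three-forms.

The first purpose of this paper is to prove Conjecture \ref{conj}, in all dimensions and degrees, with the denominator $4$ in place of $2$. The second purpose is to obtain the conjectured constant for a class of curvature operators on which it is sharp. We do not prove the conjecture in full. Remark \ref{rmk loss} identifies the one term that accounts for the missing factor.

\begin{theorem}\label{thm Betti}
Let $2\leq p\leq n-2$. If a closed Riemannian manifold $(M^n,g)$ has $\frac{p(n-p)}4$-positive curvature operator, then $b_p(M)=0$.
\end{theorem}

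By Example \ref{eg product}, the number $\frac{p(n-p)}4$ cannot be replaced by anything larger than $p(n-p)$. Thus the optimal threshold for the $p$-th Betti number has order $p(n-p)$. In the middle degree it is quadratic in $n$, while the thresholds in Theorem \ref{thm PW} are linear.

The rigidity statement that accompanies Theorem \ref{thm Betti} is as follows.

\begin{theorem}\label{thm rigid}
Let $2\leq p\leq n-2$ and let $(M^n,g)$ be a closed connected Riemannian manifold with $\frac{p(n-p)}4$-nonnegative curvature operator. Then every harmonic $p$-form is parallel, and either $b_p(M)=0$ or $M$ has nonnegative curvature operator.
\end{theorem}

Combining Theorems \ref{thm PW} and \ref{thm Betti}, we can replace the number $\lceil\frac n2\rceil$ in the homology sphere theorem of \cite{PW21} by $n-4$.

\begin{theorem}\label{thm sphere}
A closed connected orientable Riemannian manifold of dimension $n\geq10$ with $(n-4)$-positive curvature operator is a rational homology sphere.
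\end{theorem}

These results come from a pointwise inequality. Write the Hodge Laplacian as $\nabla^*\nabla+\W_R$. Let $R=R_+-R_-$ be the decomposition of $R$ into its positive and negative parts, and let $|R|=R_++R_-$. The estimate behind Theorem \ref{thm PW} gives $\W_R\geq-\min\{p,n-p\}\tr R_-$ on $p$-forms. Wink's algebraic conjecture \cite[Conjecture A]{Wink26}, which implies Conjecture \ref{conj}, is equivalent to
\begin{equation}\label{eq conj}
\W_R\geq-2\tr R_-
\end{equation}
for all algebraic curvature operators (see Remark \ref{rmk dual}). We prove

\begin{theorem}\label{thm four}
Let $R$ be an algebraic curvature operator on a Euclidean vector space $V$. Then every $\vp\in\Lambda V$ satisfies
\[
\langle\W_R\vp,\vp\rangle\geq-4\,(\tr R_-)\,|\vp|^2.
\]
If equality holds for some $\vp\neq0$, then $R\geq0$.
\end{theorem}

\begin{theorem}\label{thm two}
Let $R$ be an algebraic curvature operator on an $n$-dimensional Euclidean vector space, and let $h$ be the Ricci contraction of $|R|$. Then
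\[
\W_R\geq-2\tr R_--\tfrac14\left(\sqrt n\,|h|-\tr h\right).
\]
In particular, \eqref{eq conj} holds if $h$ is a multiple of the metric.
\end{theorem}

Theorem \ref{thm two} is sharp in the middle degree of every dimension divisible by four (see Example \ref{eg equality}).

Our approach resembles the method used by Li \cite{Li24}, following Cao, Gursky and Tran \cite{CGT23}, for the curvature operator of the second kind. There one evaluates the operator on a family of test tensors and adds the resulting inequalities over several frames. The first Bianchi identity then combines the mixed terms into a quantity with a useful sign. We study the operator $\W_R$ using test forms built from a given form $\vp$ and the eigenforms of $R$. Summing over an orthonormal frame and using the Bianchi identity leaves a sum of squares (Proposition \ref{prop cubic}). This already gives Theorem \ref{thm two}. For Theorem \ref{thm four} we take an extremal pair $(R,\vp)$ and vary $R$ by linear changes of coordinates, which preserve the Bianchi identity.

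Several ingredients are known in other contexts. The positivity behind Proposition \ref{prop cubic} is the $T_2$ condition of quantum chemistry \cite{Erdahl78, ZBFOP04}, and a related argument was used by Christiansen \cite{Christiansen24} to estimate fermionic two-body operators. Proposition \ref{prop pair} is an instance of the standard double commutator inequality for ground states. Extremizing over linear changes of coordinates is familiar from the work of Lewis \cite{Lewis78}. That the Bianchi identity can be used to improve Theorem \ref{thm PW} is the idea of Wink \cite{Wink26}.

The paper is organized as follows. Section 2 fixes conventions and presents the examples. Section 3 collects algebraic identities, and Section 4 derives two inequalities from test forms. Theorems \ref{thm two} and \ref{thm four} are proved in Sections 5 and 6. The geometric theorems are deduced in Section 7.

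\section{The Curvature Operator and Differential Forms}

Let $(V,g)$ be a Euclidean vector space with orthonormal basis $\{e_1,\dots,e_n\}$. The forms $e_{i_1}\wedge\cdots\wedge e_{i_p}$ with $i_1<\cdots<i_p$ are an orthonormal basis of $\Lambda V=\bigoplus_p\Lambda^pV$. We identify the two-form $\xi=\sum_{i<j}\xi_{ij}e_i\wedge e_j$ with the skew-symmetric matrix $(\xi_{ij})$, so that $\langle\xi,\eta\rangle=\frac12\tr(\xi^T\eta)$. For symmetric matrices we use $\langle S,T\rangle=\tr(ST)$, which is nonnegative if $S,T\geq0$. Products such as $\xi\eta$ and $S\xi$ are matrix products. We write $\{A,B\}=AB+BA$.

For $v\in V$, let $a(v)$ be interior multiplication by $v$, so that $a(v)^*=v\wedge\cdot\,$. Put $a_i=a(e_i)$. Then
\begin{equation}\label{eq CAR}
\{a_i,a_j\}=0,\qquad\{a_i,a_j^*\}=\delta_{ij}.
\end{equation}
For a matrix $X$ and a two-form $\xi$, define operators on $\Lambda V$ by
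\[
\rho(X)=\sum_{i,j}X_{ij}a_i^*a_j,\qquad
\sigma(X)=\rho(X)-\tfrac12\tr X,\qquad
\iota(\xi)=\tfrac12\sum_{i,j}\xi_{ij}a_ja_i.
\]
Here $\rho(X)$ is the derivation induced by $X$. We have $\sigma(X)^*=\sigma(X^T)$ and $\iota(\xi)^*=\xi\wedge\cdot\,$.

An algebraic curvature operator is a symmetric operator $R$ on $\Lambda^2V$ whose components $R_{ijkl}=\langle R(e_i\wedge e_j),e_k\wedge e_l\rangle$ satisfy the first Bianchi identity. By the spectral theorem we can write
\begin{equation}\label{eq spectral}
R=\sum_\a\e_\a\,\w_\a\otimes\w_\a,\qquad\e_\a=\pm1,
\end{equation}
where the $\w_\a$ are nonzero, mutually orthogonal two-forms. Then $R(\w_\a)=\e_\a|\w_\a|^2\w_\a$. Let $I_\pm=\{\a:\e_\a=\pm1\}$ and set
\[
h_\pm=\sum_{\a\in I_\pm}\w_\a^T\w_\a\geq0,\qquad h=h_++h_-.
\]
These are the Ricci contractions of $R_\pm$ and of $|R|$. In particular, $\Ric=h_+-h_-$ and $\tr h=2\tr|R|$.

The curvature term of the Hodge Laplacian is
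\begin{equation}\label{eq W}
\W_R=-\sum_\a\e_\a\,\rho(\w_\a)^2;
\end{equation}
see \cite{Poor80} or \cite[Section 1]{PW21}. It is linear in $R$ and preserves the degree.

We end the section with three examples.

\begin{example}\label{eg sphere}
The unit sphere has $R=\id$, and $\W_{\id}=p(n-p)$ on $\Lambda^pV$.
\end{example}

\begin{example}\label{eg product}
The curvature operator of the product of unit spheres $\mathbb S^p\times\mathbb S^{n-p}$ has the eigenvalue $0$ with multiplicity $p(n-p)$, and all its other eigenvalues equal $1$. It is $k$-positive for every $k>p(n-p)$, although $b_p\neq0$.
\end{example}

\begin{example}\label{eg equality}
Let $q$ be even, and let $V=\R^{2q}$ have orthonormal basis $e_1,\dots,e_q,f_1,\dots,f_q$. Put
\[
\eta_{ij}=e_i\wedge e_j-f_i\wedge f_j,\qquad
\w=\sum_ie_i\wedge f_i,\qquad
R=\sum_{i<j}\eta_{ij}\otimes\eta_{ij}-\w\otimes\w.
\]
Since $\sum_{i<j}\eta_{ij}\wedge\eta_{ij}=\w\wedge\w$, the operator $R$ satisfies the Bianchi identity. We have $\tr R_-=q$ and $h=q\,\id$.

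Identify $(\R^2)^{\otimes q}$ with the span of the $q$-forms $w_1\wedge\cdots\wedge w_q$ with $w_i\in\{e_i,f_i\}$. Let $X_i$ and $J_i$ act on the $i$-th factor by
\[
X_ie_i=f_i,\quad X_if_i=e_i,\qquad J_ie_i=-f_i,\quad J_if_i=e_i.
\]
Then $\rho(\w)=\sum_iJ_i$. The operator $-\rho(\eta_{ij})^2$ annihilates $e_i\wedge e_j$ and $f_i\wedge f_j$, and it sends both $e_i\wedge f_j$ and $f_i\wedge e_j$ to $2(e_i\wedge f_j+f_i\wedge e_j)$. So it agrees with $2(X_iX_j-J_iJ_j)$ on symmetric tensors. On such tensors,
\[
\W_R=2\sum_{i<j}(X_iX_j-J_iJ_j)+\Big(\sum_iJ_i\Big)^2=\Big(\sum_iX_i\Big)^2-2q.
\]
The symmetrization $\vp$ of $(e+f)^{\otimes q/2}\otimes(e-f)^{\otimes q/2}$ is annihilated by $\sum_iX_i$. Hence $\W_R\vp=-2(\tr R_-)\vp$, and equality holds in Theorem \ref{thm two}. That the constant $2$ cannot be improved was already shown in \cite{Wink26}.
\end{example}

\section{Algebraic Identities}

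In this section we record the commutation relations and the consequences of the Bianchi identity that will be needed. For a linear map $A$ of $\Lambda^2V$, put
\[
\Gamma(A)=\sum_{j<l}\iota\big(A(e_j\wedge e_l)\big)^*\,\iota(e_j\wedge e_l).
\]
In particular, $\Gamma(\w\otimes\w)=\iota(\w)^*\iota(\w)$. For a matrix $X$, let $\Lambda^2X$ denote the map $\xi\mapsto X\xi X^T$.

\begin{lemma}\label{lem comm}
For $v\in V$, two-forms $\xi,\eta$ and a matrix $X$, we have
\begin{align}
[\iota(\xi),a(v)^*]&=a(\xi^Tv),\label{eq c1}\\
[\iota(\xi),\iota(\eta)^*]&=\sigma(\eta\xi),\label{eq c2}\\
[\sigma(X),\iota(\xi)^*]&=\iota(X\xi+\xi X^T)^*,\label{eq c3}\\
\rho(X)^2&=\rho(X^2)+2\Gamma(\Lambda^2X).\label{eq c4}
\end{align}
\end{lemma}

\begin{proof}
Identity \eqref{eq c1} is immediate from \eqref{eq CAR}. Applying it to both factors of $a_i^*a_j^*$ gives
\[
[\iota(\xi),\iota(\eta)^*]
=\tfrac12\sum_{i,j}\eta_{ij}\big(a(\xi^Te_i)a_j^*+a_i^*a(\xi^Te_j)\big)
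=\langle\xi,\eta\rangle+\rho(\eta\xi).
\]
This is \eqref{eq c2}, because $\tr(\eta\xi)=-2\langle\xi,\eta\rangle$. Identity \eqref{eq c3} says that $\rho(X)$ is a derivation. Finally, \eqref{eq c4} follows from $a_i^*a_ja_k^*a_l=\delta_{jk}a_i^*a_l+a_i^*a_k^*a_la_j$.
\end{proof}

From now on, $R$ is an algebraic curvature operator written as in \eqref{eq spectral}. We abbreviate $\iota_\a=\iota(\w_\a)$ and define
\[
\M_R=\sum_\a\e_\a\{\iota_\a^*,\iota_\a\}.
\]
This operator is linear in $R$. The same formula therefore holds for any decomposition of the form \eqref{eq spectral}, orthogonal or not.

\begin{lemma}\label{lem Bianchi}
The following relations hold.
\begin{enumerate}
\item $\W_R=\tr R-\M_R$.
\item $\sum_\a|\w_\a|^2\{\iota_\a^*,\iota_\a\}=\sum_{\a,\b}\e_\a\e_\b\,\sigma(\w_\a\w_\b)^2$.
\item $\tr(R_-^2)\leq\frac12\langle h,h_-\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Bianchi identity $R_{ijkl}=R_{ikjl}-R_{iljk}$ gives $\frac12\sum_{k,l}R_{ijkl}\xi_{kl}=\sum_{k,l}R_{ikjl}\xi_{kl}$ for every two-form $\xi$. In other words,
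\begin{equation}\label{eq Bianchi}
R=\sum_\a\e_\a\,\Lambda^2\w_\a.
\end{equation}
Also, \eqref{eq c2} gives
\begin{equation}\label{eq anti}
\{\iota_\a^*,\iota_\a\}=2\iota_\a^*\iota_\a+\rho(\w_\a^2)+|\w_\a|^2.
\end{equation}

(1). By \eqref{eq W}, \eqref{eq c4} and \eqref{eq Bianchi}, we have $\W_R=-\sum_\a\e_\a\rho(\w_\a^2)-2\Gamma(R)$. Now compare with \eqref{eq anti}.

(2). It follows from \eqref{eq Bianchi} that
\begin{align*}
\sum_{\a,\b}\e_\a\e_\b\,\Lambda^2(\w_\a\w_\b)&=R^2=\sum_\a|\w_\a|^2\,\w_\a\otimes\w_\a,\\
\sum_{\a,\b}\e_\a\e_\b\,(\w_\a\w_\b)^2&=-\sum_\b\e_\b R(\w_\b)\,\w_\b=-\sum_\b|\w_\b|^2\w_\b^2.
\end{align*}
By orthogonality, $\tr(\w_\a\w_\b)=-2\delta_{\a\b}|\w_\a|^2$. We expand $\sigma(X)^2=\rho(X)^2-(\tr X)\rho(X)+\frac14(\tr X)^2$ with $X=\w_\a\w_\b$ and use \eqref{eq c4}. The right-hand side of (2) becomes
\[
\sum_\a|\w_\a|^2\Big(2\iota_\a^*\iota_\a-\rho(\w_\a^2)+2\rho(\w_\a^2)+|\w_\a|^2\Big).
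\]
By \eqref{eq anti}, this equals the left-hand side.

(3). Using \eqref{eq Bianchi} and $|\tr(X^2)|\leq\tr(X^TX)$, we get
\begin{align*}
\tr(R_-^2)=-\sum_{\b\in I_-}\langle R(\w_\b),\w_\b\rangle
&=-\tfrac12\sum_{\b\in I_-}\sum_\a\e_\a\tr\big((\w_\b\w_\a)^2\big)\\
&\leq\tfrac12\sum_{\b\in I_-}\sum_\a\langle\w_\a^T\w_\a,\w_\b^T\w_\b\rangle=\tfrac12\langle h,h_-\rangle.\qedhere
\end{align*}
\end{proof}

Given a unit form $\vp\in\Lambda V$, we set
\[
v_{\a\b}=\sigma(\w_\a\w_\b)\vp.
\]
Note that $\sigma(\w_\a\w_\b)^*=\sigma(\w_\b\w_\a)$. The next lemma controls the part of this family that comes from $R_-$.

\begin{lemma}\label{lem cross}
For every unit form $\vp$,
\[
4\sum_{\a,\b\in I_-}|v_{\a\b}|^2\leq2\langle h,h_-\rangle+|h_-|^2.
\]
\end{lemma}

\begin{proof}
Let $P_{ij}=a_i^*a_j$ and $E_{ij}=P_{ij}-\frac12\delta_{ij}$. By \eqref{eq CAR},
\[
\{P_{ij},P_{kl}\}+\{P_{kj},P_{il}\}=\delta_{jk}P_{il}+\delta_{ij}P_{kl}+\delta_{il}P_{kj}+\delta_{kl}P_{ij},
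\]
and therefore
\begin{equation}\label{eq E}
\{E_{ij},E_{kl}\}+\{E_{kj},E_{il}\}=\tfrac12(\delta_{il}\delta_{jk}+\delta_{ij}\delta_{kl}).
\end{equation}
In the rest of the proof, $\a$ and $\b$ range over $I_-$. Define matrices $Y^{rs}$ by $Y^{rs}_{jk}=\sum_\a(\w_\a)_{jr}(\w_\a)_{ks}$. Then
\[
c_{ijkl}:=\sum_{\a,\b}(\w_\a\w_\b)_{ji}(\w_\a\w_\b)_{kl}=\sum_{r,s}Y^{rs}_{jk}Y^{rs}_{il}.
\]
We multiply \eqref{eq E} by $c_{ijkl}$ and sum, using the first expression for $c_{ijkl}$ in the first term and the second expression in the second term. This gives
\begin{align*}
&\sum_{\a,\b}\{\sigma(\w_\a\w_\b)^*,\sigma(\w_\a\w_\b)\}+\sum_{r,s}\{\sigma(Y^{rs})^*,\sigma(Y^{rs})\}\\
&\qquad=\tfrac12\sum_{\a,\b}\Big(\tr\big((\w_\a\w_\b)^T\w_\a\w_\b\big)+\big(\tr(\w_\a\w_\b)\big)^2\Big)
=\tfrac12|h_-|^2+2\tr(R_-^2).
\end{align*}
The second sum on the left is a nonnegative operator. Evaluating on $\vp$, we obtain
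\[
2\sum_{\a,\b}|v_{\a\b}|^2\leq\tfrac12|h_-|^2+2\tr(R_-^2).
\]
Part (3) of Lemma \ref{lem Bianchi} finishes the proof.
\end{proof}

\section{Test Forms}

In this section we derive two inequalities for a unit form $\vp\in\Lambda V$. For a choice of signs $s=(s_\a)$, let
\[
h^s=\sum_\a s_\a\,\w_\a^T\w_\a,
\]
and let $m^s$ be the symmetric matrix determined by
\begin{equation}\label{eq m}
\langle m^s,S\rangle=\sum_\a s_\a\Big(\big\langle\iota_\a\vp,\iota(\{S,\w_\a\})\vp\big\rangle+\big\langle\iota_\a^*\vp,\iota(\{S,\w_\a\})^*\vp\big\rangle\Big)
\end{equation}
for all symmetric $S$. Only two choices will be used: $s_\a=1$, for which $h^s=h$, and $s_\a=\e_\a$, for which $h^s=\Ric$.

\begin{proposition}\label{prop cubic}
For every unit form $\vp$ and every choice of signs $s$,
\[
|m^s|^2-\langle m^s,h^s\rangle\leq\sum_{\a,\b}\e_\a\e_\b\langle v_{\a\b},v_{\b\a}\rangle-\sum_{\a,\b}s_\a s_\b|v_{\a\b}|^2.
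\]
\end{proposition}

\begin{proof}
For $1\leq i\leq n$, define
\[
\theta_i=\sum_\a s_\a\,a(\w_\a^Te_i)^*\,\iota_\a,\qquad
\tilde\theta_i=\sum_\a s_\a\,\iota_\a\,a(\w_\a^Te_i)^*.
\]
By \eqref{eq c1}, $\theta_i-\tilde\theta_i=a(h^se_i)$. For symmetric $S$, consider the following elements of $(\Lambda V\oplus\Lambda V)^n$:
\[
u=(\theta_i\vp,\tilde\theta_i^*\vp)_i,\qquad
w=(\tilde\theta_i\vp,\theta_i^*\vp)_i,\qquad
\ell(S)=\big(a(Se_i)\vp,-a(Se_i)^*\vp\big)_i.
\]
Then $u-w=\ell(h^s)$, and $|\ell(S)|=|S|$ by \eqref{eq CAR}. Since
\[
\sum_ia(Se_i)^*a(\w_\a^Te_i)^*=\sum_{j,k}(S\w_\a)_{jk}a_j^*a_k^*=\iota(\{S,\w_\a\})^*,
\]
we have $\langle u,\ell(S)\rangle=\langle m^s,S\rangle$. Taking $S=m^s$ and applying the Cauchy-Schwarz inequality gives $|m^s|\leq|u|$. Therefore
\begin{equation}\label{eq uw}
|m^s|^2\leq|u|^2=\langle u,w\rangle+\langle m^s,h^s\rangle.
\end{equation}

It remains to compute $\langle u,w\rangle=\sum_i\langle\{\theta_i^*,\tilde\theta_i\}\vp,\vp\rangle$. Summing over the frame, we find
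\begin{align*}
\sum_ia(\w_\b^Te_i)^*a(\w_\a^Te_i)&=\langle\w_\a,\w_\b\rangle-\sigma(\w_\b\w_\a),\\
\sum_ia(\w_\a^Te_i)a(\w_\b^Te_i)^*&=\langle\w_\a,\w_\b\rangle+\sigma(\w_\b\w_\a).
\end{align*}
Each $a(v)$ commutes with $\iota_\b$, and each $a(v)^*$ commutes with $\iota_\a^*$. Hence
\begin{align*}
\sum_i\{\theta_i^*,\tilde\theta_i\}
&=\sum_{\a,\b}s_\a s_\b\Big(\langle\w_\a,\w_\b\rangle\{\iota_\a^*,\iota_\b\}-[\iota_\b,\iota_\a^*]\,\sigma(\w_\b\w_\a)\Big)\\
&=\sum_\a|\w_\a|^2\{\iota_\a^*,\iota_\a\}-\sum_{\a,\b}s_\a s_\b\,\sigma(\w_\a\w_\b)\sigma(\w_\b\w_\a),
\end{align*}
where we used orthogonality and \eqref{eq c2}. Part (2) of Lemma \ref{lem Bianchi} now yields
\[
\langle u,w\rangle=\sum_{\a,\b}\e_\a\e_\b\langle v_{\a\b},v_{\b\a}\rangle-\sum_{\a,\b}s_\a s_\b|v_{\b\a}|^2.
\]
Substituting this into \eqref{eq uw} proves the proposition.
\end{proof}

The second inequality uses the test forms $\iota_\b\vp$ and $\iota_\b^*\vp$. Their degrees differ from that of $\vp$, which is why we work on all of $\Lambda V$.

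\begin{proposition}\label{prop pair}
Suppose that the unit form $\vp$ is an eigenvector for the largest eigenvalue of $\M_R$ on $\Lambda V$. Then for every $\b$,
\[
\sum_\a\e_\a\big(|v_{\a\b}|^2+|v_{\b\a}|^2\big)\leq\langle m^\e,\w_\b^T\w_\b\rangle.
\]
\end{proposition}

\begin{proof}
Let $\mu$ be the largest eigenvalue. Since $\mu-\M_R\geq0$ and $(\mu-\M_R)\vp=0$, we have
\[
0\leq\langle(\mu-\M_R)\iota_\b\vp,\iota_\b\vp\rangle+\langle(\mu-\M_R)\iota_\b^*\vp,\iota_\b^*\vp\rangle
=\big\langle[\iota_\b^*,[\iota_\b,\M_R]]\vp,\vp\big\rangle.
\]
By \eqref{eq c2}, $[\iota_\b,\M_R]=\sum_\a\e_\a\{\sigma(\w_\a\w_\b),\iota_\a\}$. Put $S=\w_\b^T\w_\b=-\w_\b^2$. Then \eqref{eq c2} and \eqref{eq c3} give
\[
[\iota_\b^*,\iota_\a]=-\sigma(\w_\b\w_\a),\qquad[\iota_\b^*,\sigma(\w_\a\w_\b)]=\iota(\{S,\w_\a\})^*.
\]
Thus
\[
[\iota_\b^*,[\iota_\b,\M_R]]=\sum_\a\e_\a\Big(\big\{\iota(\{S,\w_\a\})^*,\iota_\a\big\}-\big\{\sigma(\w_\a\w_\b),\sigma(\w_\b\w_\a)\big\}\Big).
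\]
Evaluating on $\vp$ and using \eqref{eq m} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm two}}

\begin{proof}[Proof of Theorem \ref{thm two}]
Let $\vp$ be a unit form. We apply Proposition \ref{prop cubic} with all $s_\a=1$ and write $m=m^s$. The right-hand side equals
\[
-\tfrac12\sum_{\a,\b}|v_{\a\b}-\e_\a\e_\b v_{\b\a}|^2\leq0.
\]
So $|m|^2\leq\langle m,h\rangle$, that is, $|m-\frac12h|\leq\frac12|h|$. It follows that
\[
\tr m\leq\tfrac12\left(\tr h+\sqrt n\,|h|\right).
\]
On the other hand, taking $S=\id$ in \eqref{eq m} gives
\[
\tr m=2\sum_\a\big(|\iota_\a\vp|^2+|\iota_\a^*\vp|^2\big)\geq2\langle\M_R\vp,\vp\rangle.
\]
Since $\tr h=2\tr|R|$, we obtain
\[
\langle\M_R\vp,\vp\rangle\leq\tr|R|+\tfrac14\left(\sqrt n\,|h|-\tr h\right).
\]
The theorem now follows from part (1) of Lemma \ref{lem Bianchi} and $\tr R-\tr|R|=-2\tr R_-$.
\end{proof}

\section{Proof of Theorem \ref{thm four}}

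\begin{proof}[Proof of Theorem \ref{thm four}]
For an algebraic curvature operator $R$ and a unit form $\vp\in\Lambda V$, let
\[
F(R,\vp)=\langle\W_R\vp,\vp\rangle+4\tr R_-=\tr|R|+2\tr R_--\langle\M_R\vp,\vp\rangle.
\]
This function is continuous and positively homogeneous in $R$. Let $-\delta$ be its minimum on the compact set where $\tr|R|=1$ and $|\vp|=1$. Taking $\vp=1\in\Lambda^0V$ and $R\geq0$ shows that $\delta\geq0$. By homogeneity,
\begin{equation}\label{eq min}
F(R',\vp')+\delta\tr|R'|\geq0
\end{equation}
for every algebraic curvature operator $R'$ and every unit form $\vp'$.

Let $(R,\vp)$ be any minimizer. We shall show that $\delta=0$ and $R_-=0$. This proves both the inequality and the statement about equality. Write $R$ as in \eqref{eq spectral}, and let $m=m^\e$.

\textbf{Claim A:} $m=(1+\delta)h+2h_-$.

\textit{Proof of Claim A:} For a symmetric matrix $S$, put
\[
\w_\a(t)=(\id+tS)\,\w_\a\,(\id+tS),\qquad R_t=\sum_\a\e_\a\,\w_\a(t)\otimes\w_\a(t).
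\]
As a four-tensor, $R_t$ is the pullback of $R$ by $\id+tS$, so it satisfies the Bianchi identity. The forms $\w_\a(t)$ need not be orthogonal. However, if $P,Q\geq0$, then $\tr(P-Q)_+\leq\tr P$ and $\tr(P-Q)_-\leq\tr Q$. Hence \eqref{eq min} implies that
\[
f(t)=(1+\delta)\sum_\a|\w_\a(t)|^2+2\sum_{\b\in I_-}|\w_\b(t)|^2-\langle\M_{R_t}\vp,\vp\rangle
\]
is nonnegative, and $f(0)=0$. We have $\w_\a'(0)=\{S,\w_\a\}$ and $\langle\w_\a,\{S,\w_\a\}\rangle=\langle\w_\a^T\w_\a,S\rangle$. Together with \eqref{eq m}, this gives
\[
0=f'(0)=2\langle(1+\delta)h+2h_--m,S\rangle.
\]
Since $S$ is arbitrary, Claim A follows.

\textbf{Claim B:} $\langle m,m-h\rangle\leq4\sum_{\a,\b\in I_-}|v_{\a\b}|^2$.

\textit{Proof of Claim B:} Proposition \ref{prop cubic} with $s=\e$ gives
\begin{align*}
|m|^2-\langle m,\Ric\rangle
&\leq-\tfrac12\sum_{\a,\b}\e_\a\e_\b|v_{\a\b}-v_{\b\a}|^2\\
&\leq\sum_{\a\in I_+,\,\b\in I_-}|v_{\a\b}-v_{\b\a}|^2
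\leq2\sum_{\a\in I_+,\,\b\in I_-}\big(|v_{\a\b}|^2+|v_{\b\a}|^2\big).
\end{align*}
The form $\vp$ maximizes $\langle\M_R\vp,\vp\rangle$ among unit forms, so Proposition \ref{prop pair} applies. Summing it over $\b\in I_-$ yields
\[
\sum_{\a\in I_+,\,\b\in I_-}\big(|v_{\a\b}|^2+|v_{\b\a}|^2\big)\leq\langle m,h_-\rangle+2\sum_{\a,\b\in I_-}|v_{\a\b}|^2.
\]
Combining the two inequalities and using $\Ric+2h_-=h$ proves Claim B.

By Claim A and the nonnegativity of $h$ and $h_-$,
\[
\langle m,m-h\rangle=\langle(1+\delta)h+2h_-,\,\delta h+2h_-\rangle\geq\delta|h|^2+2\langle h,h_-\rangle+4|h_-|^2.
\]
By Claim B and Lemma \ref{lem cross},
\[
\langle m,m-h\rangle\leq2\langle h,h_-\rangle+|h_-|^2.
\]
Therefore $\delta|h|^2+3|h_-|^2\leq0$. Since $\tr h=2$, we conclude that $\delta=0$ and $h_-=0$, and hence $R_-=0$.
\end{proof}

\begin{remark}\label{rmk loss}
If the constant $4$ in the definition of $F$ is replaced by $2$, then Claim A becomes $m=(1+\delta)h$ and Claim B becomes
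\[
\delta(1+\delta)|h|^2\leq4\sum_{\a,\b\in I_-}|\sigma(\w_\a\w_\b)\vp|^2.
\]
So \eqref{eq conj} would follow if the right-hand side vanished at a minimizer. It does vanish in Example \ref{eg equality}, but we have not been able to remove it in general.
\end{remark}

\begin{remark}\label{rmk dual}
For a unit form $\vp$, define the operator $\mathcal A_\vp$ on $\Lambda^2V$ by $\langle\mathcal A_\vp\xi,\eta\rangle=\langle\rho(\xi)\vp,\rho(\eta)\vp\rangle$. Then $\langle\W_R\vp,\vp\rangle=\tr(R\mathcal A_\vp)$. The algebraic curvature operators form the orthogonal complement of $\Lambda^4V$ in $S^2(\Lambda^2V)$. Moreover, the minimum of $\tr(RA)$ over $0\leq A\leq C\id$ is $-C\tr R_-$. By the separation theorem, the following two statements are therefore equivalent:
\begin{enumerate}
\item $\langle\W_R\vp,\vp\rangle\geq-C\tr R_-$ for all algebraic curvature operators $R$;
\item there is a four-form $\eta$ with $0\leq\mathcal A_\vp+\eta\leq C\id$.
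\end{enumerate}
Conjecture A of \cite{Wink26} is statement (2) with $C=2$. Theorem \ref{thm four} proves it with $C=4$.
\end{remark}

\section{Betti Numbers}

We first restate Theorem \ref{thm four} in terms of the lowest eigenvalues.

\begin{proposition}\label{prop k}
Let $2\leq p\leq n-2$ and $k=\frac{p(n-p)}4$. For every algebraic curvature operator $R$ and every $\vp\in\Lambda^pV$,
\[
\langle\W_R\vp,\vp\rangle\geq4(\l_1+\cdots+\l_k)|\vp|^2.
\]
If equality holds for some $\vp\neq0$, then $\l_1=\cdots=\l_{\lfloor k\rfloor+1}$.
\end{proposition}

\begin{proof}
Let $\l=\l_{\lfloor k\rfloor+1}$ and $R'=R-\l\id$. This is again an algebraic curvature operator, and
\[
\tr R'_-=\sum_{i\leq\lfloor k\rfloor}(\l-\l_i)=k\l-(\l_1+\cdots+\l_k).
\]
By Example \ref{eg sphere}, $\W_R=\W_{R'}+4k\l$ on $\Lambda^pV$. Both assertions follow by applying Theorem \ref{thm four} to $R'$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm Betti} and \ref{thm rigid}]
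We may assume that $M$ is connected. Let $k=\frac{p(n-p)}4$, suppose that the curvature operator is $k$-nonnegative, and let $\vp$ be a harmonic $p$-form. The Bochner formula gives
\[
0=\int_M\Big(|\nabla\vp|^2+\langle\W_R\vp,\vp\rangle\Big).
\]
By Proposition \ref{prop k}, both terms are nonnegative, so both vanish identically. In particular, $\vp$ is parallel.

Suppose that $\vp\neq0$. Then $\vp$ has no zeros. At every point we must have $\l_1+\cdots+\l_k=0$, together with equality in Proposition \ref{prop k}. The first condition is impossible if the curvature operator is $k$-positive, and Theorem \ref{thm Betti} follows from the Hodge theorem. In general, the two conditions give $k\l_1=0$ everywhere, so $M$ has nonnegative curvature operator. This proves Theorem \ref{thm rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sphere}]
A $k$-positive operator is $k'$-positive for every $k'\geq k$. So Theorem \ref{thm PW} gives $b_p(M)=0$ for $1\leq p\leq4$. For $5\leq p\leq\frac n2$ we have
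\[
\frac{p(n-p)}4\geq\frac{5(n-5)}4\geq n-4,
\]
and Theorem \ref{thm Betti} gives $b_p(M)=0$. Poincar\'e duality takes care of the remaining degrees.
\end{proof}

\begin{thebibliography}{ZBF+04}

\bibitem[BW08]{BW08}
Christoph B\"ohm and Burkhard Wilking.
\newblock Manifolds with positive curvature operators are space forms.
\newblock {\em Ann. of Math. (2)}, 167(3):1079--1097, 2008.

\bibitem[CGT23]{CGT23}
Xiaodong Cao, Matthew~J. Gursky, and Hung Tran.
\newblock Curvature of the second kind and a conjecture of Nishikawa.
\newblock {\em Comment. Math. Helv.}, 98(1):195--216, 2023.

\bibitem[Chr24]{Christiansen24}
Martin~Ravn Christiansen.
\newblock Hilbert-Schmidt estimates for fermionic 2-body operators.
\newblock {\em Comm. Math. Phys.}, 405, 2024.

\bibitem[Erd78]{Erdahl78}
R.~M. Erdahl.
\newblock Representability.
\newblock {\em Int. J. Quantum Chem.}, 13:697--718, 1978.

\bibitem[GM75]{GM75}
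S.~Gallot and D.~Meyer.
\newblock Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne.
\newblock {\em J. Math. Pures Appl. (9)}, 54(3):259--284, 1975.

\bibitem[Lew78]{Lewis78}
D.~R. Lewis.
\newblock Finite dimensional subspaces of $L_p$.
\newblock {\em Studia Math.}, 63:207--212, 1978.

\bibitem[Li24]{Li24}
Xiaolong Li.
\newblock Manifolds with nonnegative curvature operator of the second kind.
\newblock {\em Commun. Contemp. Math.}, 26, 2024.

\bibitem[Mey71]{Meyer71}
Daniel Meyer.
\newblock Sur les vari\'et\'es riemanniennes \`a op\'erateur de courbure positif.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A-B}, 272:A482--A485, 1971.

\bibitem[Poo80]{Poor80}
W.~A. Poor.
\newblock A holonomy proof of the positive curvature operator theorem.
\newblock {\em Proc. Amer. Math. Soc.}, 79(3):454--456, 1980.

\bibitem[PW21]{PW21}
Peter Petersen and Matthias Wink.
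\newblock New curvature conditions for the Bochner technique.
\newblock {\em Invent. Math.}, 224(1):33--54, 2021.

\bibitem[Win26]{Wink26}
Matthias Wink.
\newblock A Thorpe trick for the Bochner technique.
\newblock {\em arXiv:2609.11653}, 2026.

\bibitem[ZBF+04]{ZBFOP04}
Z.~Zhao, B.~J. Braams, M.~Fukuda, M.~L. Overton, and J.~K. Percus.
\newblock The reduced density matrix method for electronic structure calculations and the role of three-index representability conditions.
\newblock {\em J. Chem. Phys.}, 120:2095--2104, 2004.

\end{thebibliography}

\end{document}
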